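\documentclass[a4paper, 12pt]{article}

\usepackage{amsfonts, amsmath, amssymb, amsthm, mathtools, enumerate}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\U{\mathcal{U}}
\def\G{\mathcal{G}}
\def\LL{\mathcal{L}}
\def\M{\mathcal{M}}
\def\ii{\mathrm{i}}
\def\ee{\mathbf{e}}
\def\eps{\varepsilon}

\title{The Birkhoff Conjecture for Smooth Multi-Dimensional Convex Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} \noindent
The billiard inside an ellipsoid is integrable, and its first integrals stop trajectories from drifting towards the boundary. We prove that in three or more dimensions no other table is integrable in this way: if the billiard map of a closed $C^\infty$ hypersurface of positive curvature is Liouville integrable up to the boundary of its phase space, then the hypersurface is an ellipsoid. We assume no analyticity, symmetry, twist condition, or closeness to an ellipsoid.
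\end{abstract}

\section{Introduction}

Let $d \geq 3$, and let $\Gamma \subset \R^d$ be a closed connected $C^\infty$ hypersurface with positive principal curvatures. The billiard map $f$ sends each collision of a particle with $\Gamma$ to the next one. Its phase space $M$ is a symplectic manifold of dimension $2d-2$, whose boundary $\partial M$ consists of the unit vectors tangent to $\Gamma$. We say that the billiard is \emph{integrable near the boundary} if:
\begin{enumerate}[{[}{B}1{]}]
\item there are $C^\infty$ first integrals $F_1, \ldots, F_{d-1}$ of $f$, in involution, on a neighbourhood of $\partial M$ in $M$;
\item their differentials, taken in $M$, are linearly independent at a dense set of points of $\partial M$.
\end{enumerate}
The neighbourhood may be arbitrarily thin, and nothing is required of the singular fibres or of the frequencies. An ellipsoid with distinct axes satisfies [B1,2] by the theorems of Jacobi and Chasles (see \cite{T1}). We prove the following converse.

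\begin{theorem*}
If $d \geq 3$ and the billiard is integrable near the boundary, then $\Gamma$ is an ellipsoid.
\end{theorem*}

For $d=2$ the corresponding assertion is the Birkhoff conjecture. It was proved for billiards whose whole phase space is foliated by invariant curves \cite{B}, near ellipses \cite{ADK, KS}, for polynomial integrals \cite{BM1, Gl}, and for centrally symmetric tables foliated up to the 4-periodic orbits \cite{BM2}. Two recent preprints \cite{O1, O2} treat all smooth planar tables, and need only a continuous foliation near the boundary. They first show that the table is analytic and then that it is an ellipse. We follow the same order, but do not use their results.

In higher dimensions, Berger and Gruber showed that caustics occur only in ellipsoids \cite{Be, Gr}. This does not decide the question of integrability, because an invariant hypersurface in $M$ need not consist of the lines tangent to a hypersurface of $\R^d$ (see Bialy's Problem 4 in \cite{P}). Moreover, Mironov and Yin found that billiards inside a large class of convex cones are integrable \cite{MY}. Those tables are unbounded, and one of their principal curvatures vanishes. To our knowledge, no classification of integrable closed tables with $d \geq 3$ has been published.

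Our starting point is the work of Clarke and Turaev on Arnold diffusion \cite{CT}. In the plane, Lazutkin's invariant curves keep the angle of reflection away from zero \cite{L}. Clarke and Turaev proved that for $d \geq 3$ the angle tends to zero along some trajectory of a generic analytic table, provided the geodesic flow has a transverse homoclinic orbit. They pointed out that a statement about \emph{every} table would call for a different, possibly non-perturbative, method. The difficulty is that the angle is governed by an adiabatic invariant which is conserved to all orders \cite{M}. We give a method that detects the effects beyond all orders on an arbitrary smooth table. It shows that integrability, the classical obstruction to diffusion, is confined to ellipsoids. It does not construct drifting trajectories, and so it does not settle whether every table in the class of \cite{CT} has them.

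The proof studies the formal vector field $\log f$, which is the Hamiltonian field of the adiabatic invariant. Several of the ideas have well-known sources. The vanishing of resonant Fourier coefficients in an integrable system goes back to Poincar\'e, and also underlies \cite{ADK, KS}. Factorial bounds on $\log f$ belong to averaging theory \cite{N}, and we obtain them by interpolation as in \cite{GV}. Our induction on the number of derivatives is modelled on the proof of analyticity for elliptic equations \cite{F}. P\'erez-Marco used potential theory to propagate bounds on normal forms \cite{PM}. Complex inflection points obstruct polynomial integrability in \cite{T2, BM1, Gl}. Here they enter through a parabolic germ with nontrivial \'Ecalle--Voronin invariants \cite{E, V}.

\section{Geometry of the Table, Dynamics, and Results} \label{sec_results}

\subsection{The Table}

Let $n(x)$ be the inward unit normal and $S(x) = -Dn(x)$ the shape operator, regarded as a symmetric $d \times d$ matrix with $Sn=0$. The normal curvature is $\kappa(x,w) = \langle S(x) w, w \rangle$. Near each of its points, $\Gamma$ is the graph of a function $\phi$ over the tangent plane. We use the following classical result; see \cite{NP} or Chapter IV of \cite{NS}.

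\begin{theorem*}[Maschke, Pick, Berwald]
Let $d \geq 3$, and let $\phi$ be a smooth function with nondegenerate Hessian on a connected open subset of $\R^{d-1}$. Its graph lies in a quadric if and only if, at every point, the cubic polynomial $e \mapsto D^3 \phi (e,e,e)$ is divisible by $D^2 \phi (e,e)$.
\end{theorem*}

\subsection{The Billiard Map}

The phase space is $M = \{ (x,u) \in T\Gamma : |u| \leq 1 \}$, where $(x,u)$ stands for the velocity $u + \sqrt{1-|u|^2} \, n(x)$. The map $f$ preserves $dx \wedge du$ in the interior and fixes each point of $\Sigma = \partial M$. Near $\Sigma$ we use the coordinates
\begin{equation} \label{eq_zh}
z = (x,w) = (x, u/|u|) \in \Sigma, \qquad h = 2 \kappa(z)^{-1/3} \sqrt{1-|u|^2}.
\end{equation}
The smooth functions on $M$ near $\Sigma$ are exactly the smooth functions of $(z,h^2)$. We call $x$ the \emph{footpoint} of $z$.

\subsection{The Geodesic Flow}

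The geodesic vector field on $\Sigma$ is $X = w \cdot \partial_x + \kappa \, n \cdot \partial_w$. We put
\[
Z = \kappa^{-2/3} X, \qquad U = (x,w,n,S),
\]
and regard $U$ as a vector-valued function on $\Sigma$.

Near $z_0 = (x_0,w_0)$ we use the chart $\zeta = (x',w')$. Here $x'$ is the projection of $x-x_0$ to $T_{x_0}\Gamma$, and $w'$ is the projection of $w$ to $w_0^\perp \cap T_{x_0}\Gamma$. In this chart, $w$ and $Z$ are analytic functions of $(w',n,S)$. The \emph{flow box coordinates} $(t,y)$ at $z_0$ describe the point $\zeta(t,y)$ reached in time $t$ along $Z$ from a point $y$ of the hyperplane $Z(z_0)^\perp$. In them $Z = \partial_t$. We write
\[
\U = \big( U, \ \partial \zeta / \partial (t,y) \big).
\]
By compactness, the derivatives of any fixed order of these charts are bounded uniformly in $z_0$.

\subsection{Results}

\begin{theorem} \label{theorem_main}
Let $d \geq 3$. If $\Gamma$ satisfies [B1,2], then it is an ellipsoid.
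\end{theorem}

There is also a local version, which needs independence at one point only.

\begin{theorem} \label{theorem_local}
Let $d \geq 3$. Suppose that [B1] holds and that $dF_1, \ldots, dF_{d-1}$ are independent at $z_0 \in \Sigma$. Then a neighbourhood in $\Gamma$ of the footpoint of $z_0$ lies in a quadric.
\end{theorem}

In Section \ref{sec_generator} we define the formal vector field $\log f = \sum h^k Y_k$. For an analytic table its coefficients are at most $C^k k!$. We say that $f$ has type zero if $|Y_k|^{1/k} = o(k)$.

In Section \ref{sec_boundary} we write the motion near $\Gamma$ as a periodically forced system. We then turn integrability into a single inequality, Lemma \ref{lemma_resonance}. It uses only a fixed number of derivatives of the first integrals, so it can be applied to truncations of $\log f$ of arbitrarily high order.

Section \ref{sec_analytic} contains the main step: the table is analytic. At an order $k$ where analytic estimates first failed, $Y_k$ would be dominated by a multiple of $Z^k \log \kappa$, which Lemma \ref{lemma_resonance} forces to be small. This controls derivatives along geodesics only. The others are recovered from the algebraic dependence on the direction $w$.

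In Section \ref{sec_growth} a second application of Lemma \ref{lemma_resonance} shows that $f$ has type zero. In Section \ref{sec_asymptotic} we continue this bound to the complex directions where $\kappa$ vanishes. These exist because $d \geq 3$. If the cubic form does not vanish in such a direction, the billiard map reduces there to a universal germ in one variable. The appendix shows that this germ does not have type zero.

\section{The Generator of a Near-Identity Map: Definitions} \label{sec_generator}

Let $\mathcal{N}$ be a smooth or complex manifold. A map defined near $\mathcal{N} \times \{0\}$ is \emph{near-identity} if $f(z,h) = (z + O(h), h + O(h^2))$. Write $f^* g = g \circ f$. The operator $f^*-1$ raises the order of formal series in $h$, so we may define the \emph{generator}
\begin{equation} \label{eq_log}
Y = \log f = \sum_{j \geq 1} \frac{(-1)^{j-1}}{j} (f^*-1)^j .
\end{equation}
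As the logarithm of a unipotent automorphism it is a derivation, that is, a formal vector field. It is $f$-invariant and satisfies $e^Y = f^*$. It is natural under conjugation and under restriction to invariant submanifolds.

We always write vector fields in the frame $(\partial_z, h\partial_h)$, and denote the last component of $V$ by $V^h$. Thus $Y = \sum_{k \geq 1} h^k Y_k(z)$.

\begin{definition}
A holomorphic near-identity map has \emph{type zero} if $|Y_k|^{1/k} = o(k)$ locally uniformly on $\mathcal{N}$.
\end{definition}

\begin{lemma} \label{lemma_type}
Let $f$ be holomorphic and near-identity, and let $\mathcal{N}$ be connected.
\begin{enumerate}[(i)]
\item Let $g$ be a local coordinate on $\mathcal{N}$ or the function $\log h$, and let $\sigma \in [0,1]$. Locally in $z$, the series $Yg$ and $e^{\sigma Y} g - g$ agree modulo $h^{k+1}$ with holomorphic functions bounded by $C^k$ for $|h| \leq c/k$. In particular $|Y_k| \leq C^k k!$ locally uniformly.
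\item If $|Y_k|^{1/k} = o(k)$ uniformly on a nonempty open set of real points of some chart, then $f$ has type zero.
\item Type zero is preserved by local biholomorphic changes of $(z,h)$ that preserve $\{h=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|h| \leq c/k$ with $c$ small, the first $k$ iterates of $(z,h)$ stay in a fixed small neighbourhood. So the terms $j \leq k$ of \eqref{eq_log}, and of $e^{\sigma Y} - 1 = \sum_{j \geq 1} \binom{\sigma}{j} (f^*-1)^j$, give the functions in (i). Cauchy's inequality then bounds $Y_k$.

Let $E$ be the real set in (ii), and let $K \subset \mathcal{N}$ be compact. The two-constants theorem (see \cite{K}), applied along a chain of balls, gives a compact set $K'$ and $\vartheta \in (0,1)$ with
\[
\sup_K |Y_k| \leq C \sup_E |Y_k|^{\vartheta} \, \sup_{K'} |Y_k|^{1-\vartheta}.
\]
Together with (i) this proves (ii).

For (iii), work on a small ball and put $\rho_k^{-1} = \max \{ \sqrt{k}, \, \sup_{j \leq k} \|Y_j\|_\infty^{1/j} \} = o(k)$. The truncation of $Y$ at order $k$ is bounded by $k$ for $|h| \leq \rho_k$. In the new coordinates it is bounded by $Ck$ for $|h| \leq c\rho_k$, and it agrees with the new generator modulo $h^{k+1}$. Apply Cauchy's inequality.
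\end{proof}

\section{Integrable Motion Near the Boundary} \label{sec_boundary}

The goal of this section is to derive the equations for $\log f$ and the estimate that integrability imposes on it.

\subsection{The Motion Between Collisions}

Let $b_2 = \sigma^2 - \sigma + \frac16$ and $b_3 = \sigma(\sigma - \frac12)(\sigma-1)$, so that $b_3' = 3b_2$. In flow box coordinates, with $\partial = (\partial_t, \partial_y)$, put
\[
\ee = (h, \ h\, \partial \log \kappa, \ h^2 \partial^2 \log \kappa).
\]
The symbol $O(\ee^j)$ denotes an analytic function of $(\sigma, \U, \ee)$ that vanishes to order $j$ at $\ee=0$, with bounds uniform in the base point.

\begin{lemma} \label{lemma_suspension}
There is a smooth vector field $W$ on $\Sigma \times (-h_*,h_*)$, depending on a time $\sigma \in [0,1]$, whose flow $\Phi_\sigma$ from time $0$ has the following properties. We have $\Phi_1 = f$ for $h \geq 0$, and the involution $h \mapsto -h$ conjugates $\Phi_1$ to its inverse. In flow box coordinates,
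\begin{equation} \label{eq_W}
W = h \partial_t + h\, O(\ee) \cdot \partial + \Big( \tfrac23 b_3(\sigma) \, h^2 \partial_t^2 \log \kappa + O(\ee^2) \Big) h \partial_h .
\end{equation}
\end{lemma}

\begin{proof}
Write the position of the particle as $x + \rho\, n(x)$ and its velocity as $\sqrt{1-p^2}\, w + p\, n(x)$, with $z=(x,w) \in \Sigma$. Free motion is given by
\begin{gather*}
\dot \rho = p, \qquad \dot x = \sqrt{1-p^2}\, (I-\rho S)^{-1} w, \qquad \dot p = -\sqrt{1-p^2}\, \langle S \dot x, w \rangle, \\
\dot w = \langle S \dot x, w \rangle n + \frac{p}{\sqrt{1-p^2}} \big( S \dot x - \langle S \dot x, w \rangle w \big).
\end{gather*}
The right-hand sides are analytic in $(U,\rho,p)$. A collision changes the sign of $p$ at $\rho=0$. Introduce $h_0$ and $\sigma$ by
\[
\tilde p := \kappa^{-1/3} p = h_0 (\tfrac12 - \sigma), \qquad \tilde \rho := \kappa^{1/3} \rho = \tfrac12 h_0^2 \sigma (1-\sigma).
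\]
A collision then replaces $\sigma=1$ by $\sigma=0$ and keeps $(z,h_0)$ fixed. At that moment $h_0$ is the variable $h$ of \eqref{eq_zh}. With $\lambda = \dot\kappa / (3\kappa)$ we have
\[
\dot{\tilde p} = -\kappa^{2/3} - \lambda \tilde p + O(h_0^2), \qquad \dot{\tilde \rho} = \kappa^{2/3} \tilde p + \lambda \tilde \rho, \qquad h_0^2 = 4\tilde p^2 + 8 \tilde \rho,
\]
where the remainder is analytic in $(U,\sigma,h_0)$. Hence
\[
\dot h_0 = -6 b_2 \lambda h_0 + O(h_0^2), \qquad h_0 \dot \sigma = \kappa^{2/3} + O(\lambda h_0) + O(h_0^2).
\]
Taking $\sigma$ as the time, we find
\[
\frac{d(t,y)}{d\sigma} = h_0 \big( (1,0) + O(\ee) \big), \qquad \frac{d \log h_0}{d\sigma} = -2 b_2 h_0 \partial_t \log \kappa + O(\ee^2).
\]
The substitution $h = h_0 \exp ( \frac23 b_3 h_0 Z \log \kappa )$ cancels the term containing $b_2$ and gives \eqref{eq_W}. It is the identity at $\sigma = 0,1$. Finally, $(h,\sigma)$ and $(-h,1-\sigma)$ describe the same state of the particle, which gives the symmetry.
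\end{proof}

From now on $f = \Phi_1$ for both signs of $h$. Note that $W = hZ + O(h^2)$. Also, $W$ and its $z$-derivatives are holomorphic in $h$ on a fixed disc, even though $\Gamma$ is only smooth.

\subsection{Equations for the Generator}

Let $Y(\sigma) = (\Phi_\sigma)_* \log f$ and $\LL = \partial_\sigma + W$. Then $Y_1 = Z$, and
\begin{equation} \label{eq_lax}
[\LL, Y] = \partial_\sigma Y + [W,Y] = 0, \qquad Y(0) = Y(1).
\end{equation}
A second equation fixes the mean of $Y$ over $\sigma$. Let $g = (z, \log h)$ in some chart, and define $\chi$ by $g + \chi(\sigma) = (e^{\sigma Y(0)} g) \circ \Phi_\sigma^{-1}$. Then $\LL(g+\chi) = Y(g+\chi)$. Identifying $Y-W$ with its vector of components, we get
\begin{equation} \label{eq_mean}
\partial_\sigma \chi = (Y-W) + (Y-W)\chi, \qquad \chi(0) = \chi(1) = 0.
\end{equation}
The last term is the derivative of $\chi$ along $Y-W$. Both $Y-W$ and $\chi$ are $O(h^2)$.

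Let $Y^{<m} = \sum_{j<m} h^j Y_j$. By \eqref{eq_lax},
\begin{equation} \label{eq_defect}
V_m := [\LL, Y^{<m}] = \sum_{j<m} \big[ W^{\geq m-j}, h^j Y_j \big] = h^m \G_m, \qquad \G_m |_{h=0} = -\partial_\sigma Y_m,
\end{equation}
where $W^{\geq i}$ consists of the terms of $W$ of order at least $i$ in $h$. Write $|\cdot|_a$ for the maximum, over $\sigma$, of the $z$-derivatives of order at most $a$ at a given point. Cauchy's inequality in $h$ gives, for fixed $a,b$ and small $|h|$,
\begin{equation} \label{eq_defectbound}
|\partial_h^b \G_m|_a \leq \sum_{j<m} C^{m-j} \big( |Y_j|_{a+1} + j |Y_j|_a \big).
\end{equation}

\subsection{Invariant Tori}

\begin{lemma} \label{lemma_tori}
Assume the hypotheses of Theorem \ref{theorem_local}. Arbitrarily close to $z_0$ there passes a torus $T_0 \subset \Sigma$ with the following property. A neighbourhood of $T_0$ in $\Sigma \times \R$ carries smooth coordinates
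\[
\theta \in (\R/2\pi\mathbb{Z})^{d-1}, \qquad J \in \R^{d-2}, \ |J|<5, \qquad |\eta| < \eta_*,
\]
in which $T_0 = \{J=0, \eta=0\}$ and $f(\theta,J,\eta) = (\theta + \Omega(J,\eta), J, \eta)$. Moreover
\begin{equation} \label{eq_close}
(\theta,J) = (\theta,J)|_{h=0} + O(h^2), \qquad \eta = h \big( 1+O(h^2) \big).
\end{equation}
\end{lemma}

\begin{proof}
Invariance gives $ZF_i=0$ on $\Sigma$, so the Hamiltonian fields $X_{F_i}$ are tangent to $\Sigma$. Where the $dF_i$ are independent, these fields span their common kernel. So $(F_1, \ldots, F_{d-1})|_\Sigma$ has rank $d-2$ at such points, and rank at most $d-2$ everywhere.

Renumber so that $F' = (F_1, \ldots, F_{d-2})|_\Sigma$ is a submersion at $z_0$. By Sard's theorem we may move $z_0$ slightly so that $F'(z_0)$ is a regular value. Let $T_0$ be the connected component of its fibre through $z_0$. It is compact. On the nearby fibres $F_{d-1}$ is constant, by the bound on the rank. Subtract from $F_{d-1}$ a function of the other integrals and change its sign if necessary. Then near $T_0$ it is a smooth multiple of $h^2$, with positive coefficient at $z_0$.

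Where the coefficient is positive, write $F_{d-1} = c(z)^2 h^2 + O(h^4)$. The flows of the $X_{F_i}$ commute with $f$ and preserve $F_{d-1}$. Therefore on $\Sigma$ they preserve $Z/c$, which is the limit of $(f - \mathrm{Id})/\sqrt{F_{d-1}}$. They also preserve $X_{F_{d-1}}$, which on $\Sigma$ is a constant multiple of $c^2 Z$. So they preserve $c$. As they act locally transitively on the fibres, $c$ is a positive constant on $T_0$ and on each nearby fibre.

Thus the integrals are independent near $T_0$. The Liouville--Arnold construction gives smooth angles $\theta$ on $M$, and $f$ is a translation on each torus because it commutes with the flows. Let $J$ be $(F_1, \ldots, F_{d-2})$, translated and rescaled, and let $\eta = \sqrt{F_{d-1}}/c(J)$. The functions $\theta$, $J$ and $\eta/h$ are smooth in $(z,h^2)$, which gives \eqref{eq_close} and extends them to $h<0$. The formula for $f$ extends by the symmetry in Lemma \ref{lemma_suspension}.
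\end{proof}

We fix these coordinates until the end of Section \ref{sec_growth}, and denote by $T_J \subset \Sigma$ the torus with given $J$. Write $\Omega = \eta\, \omega(J,\eta)$, so that $Z = \omega(J,0) \cdot \partial_\theta$. At time $\sigma$ we use the coordinates $(\theta + \sigma \Omega, J, \eta) \circ \Phi_\sigma^{-1}$, denoted by the same letters. They coincide at $\sigma=0$ and $\sigma=1$, they still satisfy \eqref{eq_close}, and in them
\[
\LL = \partial_\sigma + \Omega(J,\eta) \cdot \partial_\theta .
\]

\subsection{The Resonance Estimate}

Call a function of $(z,h,\sigma)$ \emph{non-resonant} if its Fourier coefficient at $e^{2\pi \ii l \sigma + \ii \ell \cdot \theta}$ vanishes whenever $2\pi l + \ell \cdot \Omega(J,\eta)=0$. For example, if $I$ is $\log|\eta|$ or a component of $J$, then
\begin{equation} \label{eq_nonres}
V_m I = \LL ( Y^{<m} I )
\end{equation}
is non-resonant. Put $q = d+3$.

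\begin{lemma} \label{lemma_resonance}
Fix an integer $l \neq 0$. There is a constant $C$ with the following property. Let $\G$ be smooth, let $h^m \G$ be non-resonant for some $m \geq 1$, and put $G(z) = \int_0^1 \G(z,0,\sigma) e^{-2\pi \ii l \sigma} d\sigma$. Then for $|J| \leq 4$ and $N_0 \geq C \sqrt m$,
\begin{equation} \label{eq_resonance}
\sup_{T_J} |Z^q G| \leq C N_0^q \sup_{T_J} |G| + C \Big( \frac{1}{N_0} + \frac{m}{N_0^2} \Big) [\G].
\end{equation}
Here $[\G]$ is the supremum of $|\partial_h^b \G|_q$ over $b \leq 2q$, $|h| \leq C/N_0$, and $z$ within distance $C/N_0^2$ of $T_J$.
\end{lemma}

\begin{proof}
Fix $J$. Let $g(\theta,\eta)$ be the $l$-th harmonic in $\sigma$ of $(h/\eta)^m \G$, taken at fixed $(\theta,\eta)$. Then $g(\cdot,0) = G$, and $\hat g(\ell,\eta)=0$ when $2\pi l + \ell \cdot \Omega = 0$.

We use Fourier multipliers in $\theta$ and the uniform norm. A smooth compactly supported function of finitely many linear forms in $\ell$ acts as a superposition of translations. Its operator norm is therefore bounded independently of the linear forms.

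Let $\xi = \ell \cdot \omega(J,0)$, and take a smooth partition of unity
\[
1 = \psi_0 (\xi/N_0) + \sum_{N = N_0, 2N_0, 4N_0, \ldots} \psi(\xi/N).
\]
Here $\psi_0$ has compact support and equals $1$ near $0$, and $\psi$ is supported in $\frac12 \leq |\xi| \leq 2$. The first term contributes at most $CN_0^q \|G\|$ to $Z^q G$. Put
\[
\Pi = \psi(\xi/N)\, \psi_0(|\ell|/N^{3/2}).
\]
The multiplier $\psi(\xi/N) - \Pi$ contributes at most $C N^q N^{-3q/2} [\G] \leq CN^{-1}[\G]$. So it suffices to prove
\begin{equation} \label{eq_block}
\| \Pi G \| \leq C N^{-q} (N^{-1} + mN^{-2}) [\G].
\end{equation}

Put $\eta = s/N$. Near the support of $\Pi$ the resonance equation reads
\[
s \big( \xi/N + O(N^{-1/2}) \big) = -2\pi l.
\]
It has a bounded solution $s_\ell$, which is a smooth function of the $d$ linear forms $(\xi/N, \ell/N^{3/2})$ with uniformly bounded derivatives. Let $e(\theta,s) = g(\theta,s/N) - G(\theta)$, so that $\hat G(\ell) = -\hat e(\ell,s_\ell)$. Cut $e$ off outside a bounded interval of $s$ and write it as $\int e_\nu(\theta) e^{\ii \nu s} d\nu$. The multiplier $e^{\ii \nu s_\ell}$, cut off near the support of $\Pi$, has norm at most $C(1+|\nu|)^{d+1}$. Since $e(\theta,0)=0$, it follows that
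\[
\| \Pi G \| \leq C \max_{1 \leq b \leq q} \ \sup_{|s| \leq C} \| \Pi\, \partial_s^b e \| .
\]

By \eqref{eq_close}, the $s$-derivatives of positive order of $z$, $h$ and $(h/\eta)^m$ are respectively $O(N^{-2})$, $O(N^{-1})$ and $O(mN^{-2})$. These bounds hold in the $C^q$ norm with respect to $\theta$. By the chain rule, $\partial_s^b e$ is a sum of $\sigma$-integrals of terms $\beta \, \partial_z^\alpha \partial_h^{b'} \G$, where $|\alpha| + b' \leq b$ and
\[
\|\beta\|_{C^q} \leq C N^{-|\alpha|} (N^{-1} + mN^{-2}).
\]
Apply to each term the inequality $\|\Pi v\| \leq C N^{-a} \| (\omega(J,0) \cdot \partial_\theta)^a v \|$ with $a = q - |\alpha|$. This gives \eqref{eq_block}.
\end{proof}

\section{Analyticity of the Table} \label{sec_analytic}

In this section we prove the following result.

\begin{proposition} \label{prop_analytic}
The hypersurface $\Gamma$ is real-analytic near the footpoints of the tori $T_J$ with $|J|<4$.
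\end{proposition}

On the set $\{|J|<4\} \subset \Sigma$ define
\[
\delta = 1 - |J|^2/16, \qquad \eps = \eps_0 \delta^P, \qquad r = \eps^2,
\]
where the integer $P$ is large and $\eps_0 > 0$ is small. These functions are constant along orbits of $Z$. Put $\mu_a = a!\,(a+1)^{-5}$, and consider the estimate
\begin{equation} \label{eq_hyp}
|Z^a U| \leq \eps \mu_a r^{-a} \quad \text{on } \{|J|<4\}, \qquad 1 \leq a \leq k .
\end{equation}
We fix $k \geq 2q$ and assume \eqref{eq_hyp}. We will show that it then holds for $a=k$ with an extra factor $\frac12$. Nothing is known about derivatives of order greater than $k$, so it is essential that none of them be used.

Constants $C$ are independent of $k$, $\eps_0$ and the point. We write $A \lesssim B$ for $A \leq C \delta^{-c} B$, where the integer $c$ depends only on $d$. Only finitely many exponents $c$ occur. We choose $P$ larger than all of them, and then require $\eps_0 \leq \eps_*$, with $\eps_*$ small and independent of $k$. Thus any quantity that is $\lesssim \eps$ is as small as we need.

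\subsection{Norms on Taylor Series}

Let $g = \sum_j h^j g_j$, where the $g_j$ are formal series in several variables, the first being $t$. They may also depend on $\sigma$. For $s=0,1,2,3$ put
\[
\|g\|_s = \max \Big\{ \frac{(2\pi)^j |\partial^\alpha g_j(0)|}{\mu_{|\alpha|+j+s}} \ : \ |\alpha|+j+s \leq k, \ \sigma \in [0,1] \Big\}.
\]
We call $|\alpha|+j+s$ the \emph{order} of the coefficient.

Let $\mathcal{I}$ be the operator that annihilates the mean over $\sigma$ and divides the $l$-th harmonic by $2\pi \ii l$. Put $\mathcal{R} = \sum_{i \geq 0} (-h\partial_t)^i \mathcal{I}^{i+1}$. If $g$ is periodic in $\sigma$, then $\mathcal{R} (\partial_\sigma + h\partial_t) g$ is $g$ minus its mean.

\begin{lemma} \label{lemma_norms}
The following estimates hold.
\begin{enumerate}[(i)]
\item $\|gg'\|_s \leq C \|g\|_s \|g'\|_s$.
\item $\|hg\|_s = 2\pi \|g\|_{s+1}$, and $\|g\|_{s+1} + \|\partial g\|_{s+1} + \|h\partial_h g\|_{s+1} \leq C \|g\|_s$.
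\item $\|\mathcal{R}(h \partial_t g)\|_2 \leq C \|g(2h)\|_2$, where $g(2h) = \sum (2h)^j g_j$.
\item $\|\mathcal{R}(hg)\|_2 \leq C \|g\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule and Vandermonde's identity, (i) reduces to
\[
\sum_{b=0}^a \binom{a}{b} \mu_{b+s} \mu_{a-b+s} \leq C \mu_{a+s}.
\]
This holds because $\mu_{b+s}/b!$ is comparable to $(b+1)^{s-5}$ and $s \leq 3$. Part (ii) follows from $a \mu_{a-1} \leq C\mu_a$.

By the Cauchy--Schwarz inequality, $\mathcal{I}^i$ has norm at most $C(2\pi)^{-i}$ on $L^\infty$ for $i \geq 1$. The operator $h\partial_t$ preserves the order and has norm at most $2\pi$. Hence the operators $(h\partial_t \mathcal{I})^i$ are uniformly bounded. In (iii), a given coefficient receives at most one contribution from each $g_j$, and these decay like $2^{-j}$. In (iv), a coefficient of order $a$ receives at most $a$ contributions, each from a coefficient of $g$ of order $a-1$. We again use $a\mu_{a-1} \leq C\mu_a$.
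\end{proof}

By (i), a series $g$ with $\|g - g(0)\|_0$ small may be substituted into an analytic function. The linear approximation then holds up to $O(\|g-g(0)\|_0^2)$. Hypothesis \eqref{eq_hyp} says that $\|U - U(0)\|_0 \leq \eps$ along each orbit of $Z$, in the variable $t/r$.

\subsection{Derivatives Transverse to a Geodesic}

Let $g$ be a smooth function on $\Gamma$. By induction, $Z^a g (x,w)$ is $\kappa^{-5a/3}$ times a homogeneous polynomial in $w$ of degree $3a$. This allows us to differentiate estimates with respect to $w$.

\begin{lemma} \label{lemma_bernstein}
Fix $x \in \Gamma$ and integers $a \geq 1$, $\nu \geq 0$. Let $G = \kappa^{-5a/3} Q(w)$, where $Q$ is a homogeneous polynomial of degree at most $5a$. Suppose $|G| \leq A \delta^{-\nu}$ at all points of $\{|J|<4\}$ with footpoint $x$. Then $|\nabla_w G| \leq C (a+\nu) A \delta^{-\nu-1}$ at these points, where $\nabla_w$ is the gradient on the unit sphere.
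\end{lemma}

\begin{proof}
On a great circle $(w+se)/\sqrt{1+s^2}$ we have $G = \beta(s)^a Q(w+se)$, with $\log \beta$ uniformly bounded in $C^2$ near $0$. Choose quadratic polynomials $\tilde\beta \leq \beta$ and $\tilde\delta \leq \delta$ that touch these functions at $s=0$ and are positive for $|s| \leq \delta(x,w)/C$. The polynomial $\tilde\beta^a \tilde\delta^\nu Q(w+se)$ has degree at most $7a+2\nu$ and is bounded by $A$ on this interval. By Bernstein's inequality, its derivative at the midpoint is at most $C(a+\nu)A/\delta$. That derivative equals the derivative of $\delta^\nu G$.
\end{proof}

Fix $x_0$, and use $x'$ as a coordinate on $\Gamma$. Let $\gamma(t,w)$ be the $x'$-component of the orbit of $Z$ through $(x_0,w)$. Denote by $[\,\cdot\,]_a$ the coefficient of $t^a$.

Since $\partial_t \gamma$ is an analytic function of $U$, we have $|[\gamma]_{a+1}| \leq C\eps (a+1)^{-6} r^{-a}$ for $1 \leq a \leq k$. So by Lemma \ref{lemma_bernstein}, the square matrix $\M = (\partial_t \gamma, \ t^{-1} \nabla_w \gamma)$ satisfies
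\begin{equation} \label{eq_M}
|[\M]_a| \leq C \eps \delta^{-1} (a+1)^{-5} r^{-a}, \qquad 1 \leq a \leq k.
\end{equation}
Its constant term is $(v, \nabla_w v)$, where $v = \kappa^{-2/3} w$, and this is uniformly invertible. By Lemma \ref{lemma_norms}(i), $|[\M^{-1}]_a| \leq C (a+1)^{-5} r^{-a}$ for $0 \leq a \leq k$. The chain rule gives
\begin{equation} \label{eq_chain}
(\partial_t, \ t^{-1}\nabla_w) (g \circ \gamma) = (\nabla g \circ \gamma) \, \M .
\end{equation}

\begin{lemma} \label{lemma_mixed}
Let $g$ be a smooth function on $\Gamma$ near $x_0$. Suppose that $|Z^a g| \leq A \eps \mu_a r^{-a}$ for $1 \leq a \leq k$ at all points of $\{|J|<4\}$ with footpoint $x_0$. Then at these points
\begin{equation} \label{eq_mixed}
|Z^a \partial^\beta g| \leq A \eps L^{|\beta|} \mu_{a+|\beta|} r^{-a-|\beta|}, \qquad 1 \leq a+|\beta| \leq k,
\end{equation}
where $L = C/\delta$.
\end{lemma}

\begin{proof}
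We show by induction on $i = |\beta|$ that, with $K = a+i$,
\begin{equation} \label{eq_mixed2}
\big| [\partial^\beta g \circ \gamma]_a \big| \leq A \eps (C_1 K/\delta)^i (K+1)^{-5} r^{-K}, \qquad 1 \leq K \leq k.
\end{equation}
For $i=0$ this is the hypothesis. The right-hand side is a constant times $\delta^{-\nu}$ with $\nu \leq CK$. By Lemma \ref{lemma_bernstein}, the operator $(\partial_t, t^{-1}\nabla_w)$ therefore lowers $a$ by one at the cost of a factor $CK/\delta$. Multiplication by $\M^{-1}$ costs a further constant independent of $i$, because
\[
\sum_b (K-b)^{i+1} (K-b+1)^{-5} (b+1)^{-5} \leq C K^{i+1} (K+1)^{-5}.
\]
So if $C_1$ is large, \eqref{eq_chain} gives \eqref{eq_mixed2} for $i+1$. Finally, \eqref{eq_mixed} follows from $a!\, K^i \leq e^i K!$.
\end{proof}

Now fix $z_0$ with $|J|<4$, and let $\delta, \eps, r, L$ have their values at $z_0$. We rescale the flow box coordinates at $z_0$ by
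\begin{equation} \label{eq_scale}
t = r \tilde t, \qquad y = r \tilde y / (C_2 L), \qquad h = r \tilde h,
\end{equation}
where $C_2$ is a large constant. All norms $\|\cdot\|_s$ below refer to the rescaled variables.

\begin{lemma} \label{lemma_box}
We have $\|\U - \U(0)\|_0 \lesssim \eps$.
\end{lemma}

\begin{proof}
Let $\Theta(T) = \sum (a+1)^{-5} T^a$. Write $\ll$ for coefficientwise majorisation, and $|\xi|$ for the sum of the variables $\xi_i$. A majorisation by the derivative $\Theta^{(s)}$ is understood up to degree $k-s$.

Consider $U$ and $Z$ at the point $\zeta(t,0) + \xi$, as series in $(t,\xi)$. Apply Lemma \ref{lemma_mixed} to $x$, $n$ and $S$, and \eqref{eq_hyp} to $w'$. We find that both series, without their constant terms, are $\ll C\eps\, \Theta((t+L|\xi|)/r)$. Consequently
\[
r\, DZ(\zeta(t,0)+\xi) \ll C \eps L\, \Theta'((t+L|\xi|)/r).
\]

We have $\zeta(t,y) = \zeta(t,0) + \Xi(t,y)\, y$, where the matrix $\Xi$ solves
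\begin{equation} \label{eq_Xi}
\partial_t \Xi = \Big( \int_0^1 DZ \big( \zeta(t,0) + \lambda \Xi y \big) \, d\lambda \Big) \Xi, \qquad \Xi(0,y) = I.
\end{equation}
Suppose that $\|\Xi\|_0 \leq 2$, and that $G(t,\xi) \ll \Theta^{(s)}((t+L|\xi|)/r)$ with $s \in \{0,1\}$. Put $T = \tilde t + |\tilde y|$. Since $\Theta^i \ll C^i \Theta$, for large $C_2$ we get
\begin{equation} \label{eq_compose}
G(t, \Xi y) \ll \sum_i \frac{\Theta^{(s+i)}(\tilde t)}{i!} \Big( \frac{C |\tilde y|\, \Theta(T)}{C_2} \Big)^i \ll \Theta^{(s)}(T)\, \Theta(T) \ll C \Theta^{(s)}(T).
\end{equation}
Integration in $\tilde t$ takes the majorant $\Theta'(T)$ to $\Theta(T)$ and raises the degree. So \eqref{eq_Xi} and \eqref{eq_compose} give $\|\Xi - I\|_0 \leq C\eps L$ by induction on the degree. In particular $\|\Xi\|_0 \leq 2$.

Now \eqref{eq_compose} with $s=0$ gives the required bound for $U$ and for $\partial_t \zeta = Z$. The matrix $\partial_y \zeta$ solves $\partial_t (\partial_y \zeta) = DZ(\zeta)\, \partial_y \zeta$, and is estimated in the same way as $\Xi$.
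\end{proof}

\subsection{The Leading Term of the Generator}

Denote by $\hat Y_j^h$ the first Fourier coefficient in $\sigma$ of the component $Y_j^h$.

\begin{lemma} \label{lemma_leading}
There is a constant $c_0 \neq 0$ such that on $\{|J|<4\}$, for $j \geq 3$, $a \leq q+1$ and $j+a \leq k$,
\begin{align}
|Y_j|_a &\lesssim \eps \, (2\pi)^{-j} \mu_{j+a} r^{-j-a}, \label{eq_Ybound} \\
\big| Z^a \hat Y_j^h - c_0 (-2\pi \ii)^{-j} Z^{j+a} \log \kappa \big| &\lesssim \eps^2 (2\pi)^{-j} \mu_{j+a} r^{-j-a}. \label{eq_Ylead}
\end{align}
\end{lemma}

\begin{proof}
We work in the variables \eqref{eq_scale} and drop the tildes. Write
\[
W = h\partial_t + h^2 W', \qquad Y = h \partial_t + h^2 Y', \qquad \chi = h^2 \chi'.
\]
Lemmas \ref{lemma_norms}(ii) and \ref{lemma_box} give $\|\ee(2h)\|_0 \lesssim \eps$. Therefore \eqref{eq_W} yields
\begin{equation} \label{eq_Wprime}
\eps_1 := \|W'(2h)\|_2 \lesssim \eps, \qquad \big\| W'^h(2h) - \tfrac23 b_3 \partial_t^2 \log \kappa \big\|_2 \lesssim \eps^2 .
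\end{equation}
Since $[h\partial_t, V] = h \partial_t V - h V^h \partial_t$, equations \eqref{eq_lax} and \eqref{eq_mean} become
\begin{align}
(\partial_\sigma + h\partial_t) Y' &= h \partial_t W' + h (Y'-W')^h \partial_t + h^2 Q_1, \label{eq_1} \\
\partial_\sigma \chi' &= Y' - W' + h^2 Q_2 . \label{eq_2}
\end{align}
Here $Q_1$ and $Q_2$ are sums of products of two components of $W', Y', \chi'$, with at most one derivative $\partial$ or $h\partial_h$ in each product.

Let $y_K$ be the larger of $\|Y'\|_2$ and $\|\chi'\|_2$, computed with coefficients of order at most $K$. By Lemma \ref{lemma_norms}, up to order $K$ the series $h^2 Q_i$ and $\mathcal{R}(h^2 Q_i)$ have $\|\cdot\|_2$-norm at most $C(\eps_1 + y_{K-1})^2$.

Since $\chi'(0) = \chi'(1) = 0$, equation \eqref{eq_2} bounds the mean of $Y'$. Applying $\mathcal{R}$ to \eqref{eq_1} bounds the rest of $Y'$. Here we treat the $h$-component first, since it appears as a source in the equation for the $t$-component. Then \eqref{eq_2} bounds $\chi'$. Altogether
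\[
y_K \leq C\eps_1 + C(\eps_1 + y_{K-1})^2,
\]
so $y_k \leq 2C\eps_1$ by induction. Undoing the rescaling gives \eqref{eq_Ybound}.

The first harmonic of the $h$-component of \eqref{eq_1}, together with \eqref{eq_Wprime} and Lemma \ref{lemma_norms}(iii),(iv), now gives
\[
\Big\| \hat Y'^h - \frac{h\partial_t}{2\pi \ii + h \partial_t} \, \tfrac23 \hat b_3 \, \partial_t^2 \log \kappa \Big\|_2 \lesssim \eps^2,
\]
where the fraction is expanded in powers of $h$. Since $\hat b_3 = -6 (2\pi \ii)^{-3} \neq 0$, this is \eqref{eq_Ylead}.
\end{proof}

\subsection{Closing the Induction}

Put $E = \eps^2 \mu_k r^{-k}$.

\begin{lemma} \label{lemma_gain}
We have $|Z^k U| \lesssim E$ on $\{|J|<4\}$.
\end{lemma}

\begin{proof}
Let $m = k-q$. We apply Lemma \ref{lemma_resonance} to the non-resonant function $V_m \log|\eta| = h^m \G$, with $l=1$ and $N_0 = k/\eps$. By \eqref{eq_defect} and \eqref{eq_close}, $G = -2\pi \ii\, \hat Y_m^h$.

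Within distance $C/N_0^2$ of $T_J$, the function $r^{-k}$ changes by a bounded factor. Insert \eqref{eq_Ybound} in \eqref{eq_defectbound}. This is allowed because $j+q+1 \leq k$ for $j<m$. As $r$ is small, the sum is dominated by its last term, and this also absorbs the terms $j=1,2$. We obtain
\[
[\G] \lesssim \eps (2\pi)^{-m} \mu_k r^{-k}, \qquad N_0^q |G| \lesssim \eps^{q+1} (2\pi)^{-m} \mu_k r^{-k}.
\]
So \eqref{eq_resonance} gives $|Z^q \hat Y_m^h| \lesssim (2\pi)^{-m} E$. By \eqref{eq_Ylead},
\begin{equation} \label{eq_kappa}
|Z^k \log \kappa| \lesssim E .
\end{equation}

It remains to pass from $\kappa$ to $U$. Since $Z(x,w,n)$ is an analytic function of $U$,
\[
|Z^k (x,w,n)| \leq C \eps \mu_{k-1} r^{1-k} \leq CE.
\]
Fix $x_0$, write $\Gamma$ as the graph of $\phi$ over $T_{x_0}\Gamma$, and put $H(w) = Z^k (D^2\phi) (x_0,w)$. Each of $S$ and $D^2\phi$ is an analytic function of the other and of $n$, and they agree when $n = n(x_0)$. Linearising these functions and $\log \langle Sw,w \rangle$ along the orbit produces errors of size $CE$. Thus, using \eqref{eq_kappa},
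\[
|Z^k S| \leq C|H| + CE, \qquad |\langle Hw, w \rangle| \lesssim E.
\]

Regard $H$ as a function of $v = \kappa^{-2/3} w$, and extend it homogeneously of degree $k$. Take the coefficient of $t^{k-1}$ in \eqref{eq_chain} for $g = \partial_j \partial_l \phi$. By \eqref{eq_M} and \eqref{eq_mixed2},
\[
\big| \partial_{v_i} H_{jl} - k\, Z^{k-1} \partial_i \partial_j \partial_l \phi \big| \lesssim kE .
\]
So $\partial_{v_i} H_{jl}$ is symmetric in its three indices, up to an error $\lesssim kE$. Euler's identity then gives
\[
\big| \nabla_v \langle Hv,v \rangle - (k+2) Hv \big| \lesssim kE, \qquad \big| \nabla_v (Hv) - (k+1) H \big| \lesssim kE.
\]
By Lemma \ref{lemma_bernstein} and homogeneity, $|\nabla_v \langle Hv,v \rangle| \lesssim kE$, whence $|Hv| \lesssim E$. In the same way $|\nabla_v (Hv)| \lesssim kE$, whence $|H| \lesssim E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_analytic}]
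By Lemma \ref{lemma_gain}, if $k \geq 2q$ and $\eps_0 \leq \eps_*$, then \eqref{eq_hyp} implies the same bound for $a=k$ with a factor $\frac12$. The right-hand side of \eqref{eq_hyp} is $\mu_a \eps^{1-2a}$, which increases to infinity as $\eps_0$ decreases. So for each $k$ the estimate holds for all small $\eps_0$. Decrease $\eps_*$ so that it holds for $k=2q$ and $\eps_0 = \eps_*$.

Suppose that with $\eps_0 = \eps_*$ it fails for the first time at some $k$. Let $\eps_0 < \eps_*$ be the largest value for which it holds with this $k$. The factor $\frac12$ allows us to increase $\eps_0$, which is a contradiction. Hence \eqref{eq_hyp} holds for all $k$ with $\eps_0 = \eps_*$.

Now apply Lemma \ref{lemma_mixed} with $g = \phi$ and $a=0$. The Taylor series of $\Gamma$ over its tangent plane at each footpoint converges, with locally uniform radius and bound. By the analytic implicit function theorem, the same is true of the Taylor series in a fixed graph chart. This is the criterion for analyticity.
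\end{proof}

\section{Growth of the Generator} \label{sec_growth}

We now know that $W$ is analytic over $\{|J|<4\}$. A second use of the resonance estimate improves the factorial bound of Lemma \ref{lemma_type}(i).

\begin{proposition} \label{prop_growth}
We have $|Y_k|^{1/k} = o(k)$ uniformly on $\{|J| \leq 1\} \subset \Sigma$.
\end{proposition}

\begin{proof}
Approximate $(\theta,J)$ by analytic coordinates near $K = \{|J| \leq 3\}$, and use them to define $\chi$. Put $\mathbf{Y}_k = (Y_k, \chi_k)$. By Lemma \ref{lemma_type}(i) and composition with $\Phi_\sigma^{-1}$, we have $|\mathbf{Y}_k| \leq C_0^k k!$ on a complex neighbourhood of $K$, uniformly in $\sigma$.

Suppose the proposition is false. Then the upper limit $\beta$ of $(\max_{|J| \leq 1} |\mathbf{Y}_k|_0 / k!)^{1/k}$ is positive. Take a smooth positive function of $J$ that equals $1$ for $|J| \leq 1$ and $\beta/(4C_0)$ for $|J| \geq 2$. Multiply it by a constant to obtain a function $R$ for which
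\[
a_k = \max_K \, |\mathbf{Y}_k|_0 \, R^k / k!
\]
satisfies $\limsup a_k^{1/k} = \frac54$. The constant is at most $5/(4\beta)$, so $R \leq 1/(2C_0)$ for $|J| \geq 2$. Put
\[
A_k = \max \{ 1, a_1, \ldots, a_k \} \leq C (3/2)^k, \qquad E = A_k \, k! \, R^{-k}.
\]
We will show that $\mathbf{Y}_k = o(E)$ uniformly on $K$. Then $a_k \leq A_k/2$ for large $k$, so $a_k$ is bounded, which is a contradiction. The claim is clear where $|J| \geq 2$, so we fix a torus with $|J| \leq 2$.

We first bound derivatives. The function $u = \frac1j \log ( |\mathbf{Y}_j| / (A_j\, j!) )$ is plurisubharmonic and uniformly bounded above, and $u \leq -\log R$ on $K$. Take a real point $z$ with $|J| \leq \frac52$ and a real unit vector $e$. For small real $s$, and a suitable bounded real $c$,
\[
u(z+se) \leq -\log R(z) + \mathrm{Re}\, (cs + Cs^2).
\]
On a half-disc the same inequality holds after adding a bounded multiple of the harmonic measure of the semicircle. Hence $u(z + \ii s e) \leq -\log R(z) + C|s|$. Cauchy's inequality on discs of radius comparable to $1/j$ now gives, near our torus and for fixed $a$,
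\begin{equation} \label{eq_derivatives}
|\mathbf{Y}_j|_a \leq C j^a A_j \, j!\, R^{-j}, \qquad \text{and so} \qquad |\mathbf{Y}_{k-i}|_a \leq C k^a (C/k)^i E .
\end{equation}

Insert these bounds in \eqref{eq_lax} and \eqref{eq_defectbound}. For each component in the frame $(\partial_\theta, \partial_J, h\partial_h)$ determined by the coordinates $(\theta,J)$ on $\Sigma$, we get
\begin{equation} \label{eq_recursion}
|\partial_\sigma Y_k + Z Y_{k-1}|_a \leq C k^{a-1} E, \qquad |\partial_h^b \G_k|_a \leq C k^a E .
\end{equation}
In \eqref{eq_mean}, the coefficient of $h^k$ in $(Y-W)\chi$ is at most
\[
C k E \sum_{2 \leq i \leq k/2} (3/2)^i \binom{k}{i}^{-1} \leq CE/k,
\]
and the coefficient in $W$ is at most $C^k$. Thus $\partial_\sigma \chi_k = Y_k + O(E/k)$. It follows that the mean of $Y_k$ is $O(E/k)$, and that it suffices to prove $Y_k = o(E)$. Since $|\partial_\sigma Y_k| \leq CE$, the harmonics of $Y_k$ with $|l| > l_0$ contribute at most $CE/\sqrt{l_0}$. So it is enough to treat one fixed harmonic $l \neq 0$.

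Let $\varphi$ be the $l$-th harmonic of a component of $Y_{k-1}$, so that $|\varphi| \leq CE/k$. For the $J$- and $h$-components, apply Lemma \ref{lemma_resonance} to \eqref{eq_nonres} with $m=k$ and $N_0 = k^{3/4}$. Together with \eqref{eq_recursion} this gives $Z^{q+1} \varphi = o(k^q E)$ on the torus.

For the $\theta$-components we use
\[
V_k \theta = \LL (Y^{<k} \theta) - \sum_I \partial_I \Omega \cdot Y^{<k} I,
\]
where $I$ runs over $\log|\eta|$ and the components of $J$. Let $D = \eta \partial_\eta$. Differentiating the Fourier coefficients of \eqref{eq_nonres} at a resonance gives $D \widehat{V_k I} = \ii (\ell \cdot D\Omega)\, \widehat{Y^{<k} I}$. Therefore
\[
(D\Omega \cdot \partial_\theta) V_k \theta + \sum_I \partial_I \Omega \cdot (D-k) V_k I =: h^{k+1} \G'
\]
is non-resonant. We have $\partial_I \Omega = O(h)$, and $D = h\partial_h + O(h^2)$ by \eqref{eq_close}. So at $h=0$ the function $\G'$ is the $Z$-derivative of the $\theta$-component of $\G_k$. Moreover $[\G'] \leq Ck^{q+1} E$. Lemma \ref{lemma_resonance} and \eqref{eq_recursion} give $Z^{q+2} \varphi = o(k^{q+1} E)$.

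In both cases we apply the Landau--Kolmogorov inequality
\[
\|Z\varphi\| \leq C \|\varphi\|^{1-1/a} \|Z^a \varphi\|^{1/a}
\]
along the orbits of $Z$, and find $Z\varphi = o(E)$. By \eqref{eq_recursion}, the $l$-th harmonic of $Y_k$ is $o(E)$.
\end{proof}

\section{Complex Asymptotic Directions} \label{sec_asymptotic}

In this section $\Gamma$ is locally the graph of an analytic function $\phi(x)$, with $x$ near $0 \in \R^{d-1}$. We describe a short chord by the projections $x$ and $\bar x = x+v$ of its ends. Introduce coordinates $(x,e,s)$ by
\[
v = \tau e, \qquad e = (1,e_2, \ldots, e_{d-1}), \qquad \tau = bs,
\]
where
\[
b = D^2\phi(x)(e,e), \qquad c = D^3\phi(x)(e,e,e).
\]
For real $e$ we have $b>0$. There the passage from $(z,h)$ to $(x,e,s)$ is an analytic change of coordinates taking $\{h=0\}$ to $\{s=0\}$. The purpose of the factor $b$ is to make $f$ regular at the complex directions where $b=0$.

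\begin{lemma} \label{lemma_extension}
The billiard map extends to a holomorphic near-identity map over $\mathcal{N} = \{ |x| < \rho \} \times \C^{d-2}$, for some $\rho > 0$. If $b=0$ at $(x,e) \in \mathcal{N}$, then the $s$-axis over this point is invariant. If in addition $c \neq 0$, then in the variable $r = 1+cs$ the restriction of $f$ is the germ $r \mapsto \bar r$ at $r=1$ defined by
\begin{equation} \label{eq_germ}
\bar r^2 + \bar r = 4 - r^{-1} - r^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T(x,v) = \phi(x+v) - \phi(x) - \nabla \phi(x) \cdot v$. The scalar product of the incoming chord with $(-\nabla\phi(\bar x), 1)$ is $-T(\bar x,-v)$. So its mirror image projects to
\[
v' = v - 2T(\bar x,-v) \frac{\nabla \phi(\bar x)}{1+|\nabla\phi(\bar x)|^2},
\]
and the next step is $\bar v = \lambda v'$, where $T(\bar x, \lambda v') = \lambda T(\bar x,-v)$.

In what follows $O(\cdot)$ denotes a holomorphic multiple. Using $\tau = bs$, Taylor's formula gives
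\[
T(\bar x,-v) = \tfrac12 \tau^2 b \big( 1 + \tfrac23 cs + O(\tau) \big).
\]
Hence $v' = \tau e'$ with $e' = e + O(\tau b)$, and $D^2\phi(\bar x)(e',e') = b(1+cs+O(\tau))$. After division by $\frac12 \lambda \tau^2 b$, the equation for $\lambda$ becomes
\begin{equation} \label{eq_lambda}
\lambda \big( 1 + cs + \tfrac13 \lambda cs \big) = 1 + \tfrac23 cs + O(\tau).
\end{equation}
It has a holomorphic solution $\lambda = 1+O(s)$, whether or not $b$ vanishes. Therefore
\[
\bar x = x + \tau e, \qquad \bar e = e + O(\tau b), \qquad \bar s = \frac{\lambda s}{1+cs+O(\tau)} .
\]
This map is holomorphic and near-identity. If $b=0$, then $\tau=0$ and $(x,e)$ is fixed. In that case $\lambda = r(\bar r-1)/(r-1)$, and \eqref{eq_lambda} becomes
\[
r^2 (\bar r-1)(\bar r+2) = (2r+1)(r-1),
\]
which is \eqref{eq_germ}.
\end{proof}

The germ \eqref{eq_germ} does not depend on the table. The next lemma is proved in the appendix.

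\begin{lemma} \label{lemma_germ}
The germ \eqref{eq_germ} does not have type zero.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{theorem_main} and \ref{theorem_local}]
Let $z$ lie on a torus $T_0$ given by Lemma \ref{lemma_tori}. By Proposition \ref{prop_analytic}, $\Gamma$ is analytic near the footpoint of $z$. Place the origin there, with the first axis along $w$. By Proposition \ref{prop_growth} and Lemma \ref{lemma_type}(ii), $f$ has type zero near $z$. By Lemma \ref{lemma_type}(iii) and (ii), its extension has type zero over the whole connected manifold $\mathcal{N}$. So does its restriction to any invariant $s$-axis. Lemmas \ref{lemma_extension} and \ref{lemma_germ} then show that $c=0$ wherever $b=0$.

For real $x$ the form $D^2\phi(x)$ is positive definite, in $d-1 \geq 2$ variables. It therefore has no repeated factor, and no component of its complex zero set lies in $\{e_1=0\}$. By the Nullstellensatz it divides $D^3\phi(x)$. By the theorem of Maschke, Pick and Berwald, $\Gamma$ is a quadric near the footpoint of $z$.

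Independence of the differentials is an open condition. So under the hypotheses of Theorem \ref{theorem_local}, such footpoints are dense in a neighbourhood of the footpoint of $z_0$. In a graph chart, divisibility holds on a dense set, and hence everywhere by continuity. This proves Theorem \ref{theorem_local}.

Under [B1,2] the same argument applies in every graph chart. Thus $\Gamma$ is locally a quadric, and in particular it is analytic. Being connected, it lies in a single quadric. Being closed, it is an ellipsoid.
\end{proof}

\appendix
\section*{Appendix. The Billiard at an Inflection Point}

In this appendix we prove Lemma \ref{lemma_germ}. Let $g$ denote the germ \eqref{eq_germ}, and suppose that it has type zero. We first construct a holomorphic $g$-invariant vector field, and then show that none exists.

Expanding \eqref{eq_germ} gives
\[
g(1+\epsilon) = 1 + \epsilon - \tfrac53 \epsilon^2 + \tfrac{25}{9} \epsilon^3 + O(\epsilon^4).
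\]
So in the coordinate $\xi = 3/(5\epsilon)$ we have $g(\xi) = \xi + 1 + O(\xi^{-2})$. For large $R$, the Fatou coordinates $\Psi^\pm = \lim_{j \to \pm\infty} (g^j - j)$ are holomorphic on
\[
\Delta^\pm = \{ \pm \mathrm{Re}\, \xi > R \} \cup \{ |\mathrm{Im}\, \xi| > R \}.
\]
There $|g^j(\xi) - \xi - j| < 1$ and $|(g^j)' - 1| < \frac12$ for $\pm j \geq 0$. The functions $y^\pm = 1/(\Psi^\pm)'$ satisfy $y^\pm \circ g = g' y^\pm$.

The generator is $(1 + \sum y_j \xi^{-j}) \partial_\xi$, with $|y_j|^{1/j} = o(j)$. Let $y^{[k]}$ be the truncation of this series at order $k$, and put $L_k = \max \{ \sqrt k, \, \max_{j \leq k} |y_j|^{1/j} \} = o(k)$. The function $d_k = y^{[k]} \circ g - g' y^{[k]}$ is $O(\xi^{-k})$ at infinity, and is bounded by $Ck$ for $|\xi| \geq 2L_k$. By the Schwarz lemma,
\[
|d_k(\xi)| \leq Ck (2L_k/|\xi|)^k .
\]
The sequence $y^{[k]}(g^j \xi)/(g^j)'(\xi)$ tends to $y^\pm(\xi)$ as $j \to \pm \infty$, and its successive differences are $d_k(g^j \xi)/(g^{j+1})'(\xi)$. Summing them gives
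\[
|y^+(\xi) - y^-(\xi)| \leq C k^2 (2L_k/k)^k \qquad \text{for } |\mathrm{Im}\, \xi| \geq k+1.
\]
Thus $y^-/y^+ - 1$ decays faster than any exponential in $|\mathrm{Im}\, \xi|$. It is $g$-invariant, so it is a 1-periodic holomorphic function of $\Psi^+$ on an upper and a lower half-plane. Hence it vanishes. The functions $y^\pm$ therefore glue to a holomorphic function near infinity, bounded and bounded away from zero. We have obtained a nonzero invariant holomorphic vector field with a double zero at $r=1$.

Now put $\alpha(r) = r^2+r$ and $\beta(r) = 4 - \alpha(1/r)$. Write the vector field as $y(a) \partial_a$ in the coordinate $a = \alpha(r)$. Then $y$ has a double zero at $a=2$, and
\begin{equation} \label{eq_functional}
y(\beta(r)) = \frac{\beta'(r)}{\alpha'(r)} \, y(\alpha(r)) .
\end{equation}
We claim that $y$ extends to an entire function.

The map $\alpha$ sends $\{ \mathrm{Re}\, r > -\frac12 \} \setminus (-\frac12, 1]$ biholomorphically onto $\mathcal{D} = \C \setminus (-\infty,2]$. The function $\beta$ takes values in $(-\infty,2]$ only for $r \in [-\frac12,1]$, and $\beta'$ vanishes only at $r=-2$. So in the coordinate $a$, the germ $g = \beta \circ \alpha^{-1}$ extends to a holomorphic self-map of $\mathcal{D}$ without critical points. Its iterates form a normal family. They tend to $2$ on the real half-line $a>2$, and therefore locally uniformly on $\mathcal{D}$. The formula $y = (y \circ g^j)/(g^j)'$, with $j$ large, extends $y$ to $\mathcal{D}$.

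Let $a_0 < 2$ be minimal such that $y$ extends holomorphically to $\C \setminus (-\infty,a_0]$, and suppose that $a_0$ is finite. Then $a_0 = \beta(r_0)$ for some $r_0 \in (0,1)$. We have $\alpha(r_0) > a_0$, because $r_0 + r_0^{-1} + r_0^2 + r_0^{-2} > 4$. So the right-hand side of \eqref{eq_functional} is holomorphic near $r_0$. Since $\beta'(r_0) \neq 0$, it extends $y$ across $a_0$. This contradicts minimality and proves the claim.

Equation \eqref{eq_functional} now holds for all $r \neq 0, -\frac12$. As $r \to 0$, its right-hand side is $O(|r|^{-3})$, while $\beta(r) \sim -r^{-2}$ covers a neighbourhood of infinity. Hence $y(a) = O(|a|^{3/2})$, and $y$ is a polynomial of degree at most one. Having a double zero, it vanishes identically. This contradiction proves Lemma \ref{lemma_germ}. \qed

\end{document}
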